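\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[lemma]{Example}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\glob}{\mathrm{glob}}
\DeclareMathOperator{\Gal}{Gal}

\title{On the proportion of superelliptic curves that fail the Hasse principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

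\begin{document}

\begin{abstract}
Consider the curves $y^m=f(x,z)$, where $f$ is a binary form of degree $d\geq5$ and $m\mid d$. When $f$ has rational coefficients and is ordered by Weil height, we prove that $100\%$ of the locally soluble curves have no rational point, provided that $m$ has a prime factor less than $50$ or that $d$ is large in terms of $m$. When $f$ has integer coefficients of size at most $B$, we prove for every $m$ that $\gg B^{d+1}/(\log B)^A$ of the curves fail the Hasse principle. Both results are unconditional, and both apply to odd $m$.
\end{abstract}

\maketitle

\section{Introduction}

A curve over $\Q$ is \textit{locally soluble} if it has a point over every completion of $\Q$. It \textit{fails the Hasse principle} if it is locally soluble but has no rational point. In many natural families a positive proportion of curves are locally soluble. Poonen--Stoll \cite{PSt} proved this for hyperelliptic curves. Beneish--Keyes \cite{BK} proved it for the superelliptic curves $y^m=f(x,z)$, and found the proportion to be about $96.94\%$ when $m=3$ and $f$ is an integral sextic. In genus at least two one expects that almost none of these curves have a rational point, as Poonen--Voloch \cite{PV} conjectured for plane curves.

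The known results in this direction mostly concern $m=2$. Bhargava \cite{Bha} and Bhargava--Gross--Wang \cite{BGW} proved that a positive proportion of hyperelliptic curves of each genus fail the Hasse principle; see \cite{BSW} for other global fields. They count elements of $2$-Selmer sets by means of pencils of quadrics. For odd $m$, a count of this kind would involve the odd torsion in the class groups of the degree $d$ fields defined by the forms $f$. No bound for its average size is available.

There are also results on the twists of one fixed curve. Assuming the $abc$ conjecture, Watson \cite{Wat} used work of Granville \cite{Gra} to find many twists of a superelliptic curve that fail the Hasse principle. She also treated certain composite exponents unconditionally. Barcau--Turcas \cite{BT} recently proved that almost all quadratic twists of a fixed hyperelliptic curve have no rational points apart from Weierstrass points.

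In this article the form varies and the exponent may be odd. Fix integers $m\geq2$ and $d\geq5$ with $m\mid d$. Among the pairs with $m\mid d$ and genus at least two, this omits only $(4,4)$. Let $V(B)$ be the set of integral forms $f=\sum_{i=0}^dc_ix^iz^{d-i}$ with $\max|c_i|\leq B$, and write $\Delta(f)$ for the discriminant. For $a\in\Q^\times$ let
\begin{equation}\label{eq:curve}
C_{a,f}\colon\quad ay^m=f(x,z),
\end{equation}
a curve in $\P(1,d/m,1)$. Consider the pairs $(a,f)$ with
\[
a\in\Z,\quad 1\leq a\leq T,\quad f\in V(B),\quad \Delta(f)\neq0,\quad \gcd(a,c_0,\dots,c_d)=1 .
\]
Let $N_\loc(T,B)$ count the pairs for which $C_{a,f}$ is locally soluble, and let $N_\glob(T,B)$ count those for which it has a rational point. The case $T=1$ is the family of \cite{BK}. The case $T=B$ consists of all curves $y^m=g(x,z)$ where $g=f/a$ is a separable rational form of Weil height at most $B$.

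\begin{theorem}\label{thm:100}
Suppose that $m$ has a prime factor less than $50$, or that $d$ is sufficiently large in terms of $m$. When ordered by Weil height, $100\%$ of the locally soluble superelliptic curves of exponent $m$ and degree $d$ fail the Hasse principle.

More precisely, there is $\eta=\eta(m,d)>0$ such that, for all large $B$,
\[
\frac{N_\glob(T,B)}{N_\loc(T,B)}\ll\frac1{(\log T)^{\eta}}\qquad\text{uniformly for }\exp\big((\log\log B)^2\big)\leq T\leq B .
\]
For $(m,d)=(3,6)$ one may take $\eta=1/6$.
\end{theorem}

Thus denominators much smaller than any power of $B$ already suffice. With no denominators at all, we determine the number of failures up to a power of $\log B$, for every exponent.

\begin{theorem}\label{thm:integral}
For all $m\geq2$ and $d\geq5$ with $m\mid d$, there is $A=A(m,d)$ such that, for all large $B$,
\[
\#\{f\in V(B)\mid y^m=f(x,z)\text{ fails the Hasse principle}\}\gg\frac{B^{d+1}}{(\log B)^A}.
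\]
\end{theorem}

\begin{remark}
These results fall short of the full expectation in two ways. First, for $T=1$ we prove neither a proportion of $100\%$ nor, for odd $m$, a positive proportion. (For $m=2$, Theorem \ref{thm:integral} is weaker than \cite{BGW}.) Second, if all prime factors of $m$ exceed $50$, Theorem \ref{thm:100} leaves out finitely many $d$.
\end{remark}

The proofs do not bound any Selmer group. Let $\ell\mid m$ be prime, let $L=\Q(\theta)$ be generated by a root of $f$, and write $a=bq$ with $q$ a large prime. For each suitable ray class character of $L$ of order $\ell$ and modulus $b$, reciprocity imposes a condition on a rational point. Together these conditions force a prime of $L$ above $q$ into a small set of ray classes. The argument needs only a \textit{lower} bound for the number of characters, and such a bound holds whatever the class group of $L$ may be. We then show that, for almost every $f$, the primes of $L$ are equidistributed with respect to all these characters once their norms exceed a power of $\log B$.

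\begin{remark}
Descent by means of $x-\theta z$ is developed in \cite{PSc,BS,Mou}. Its dual form, in terms of Brauer classes, is used for hyperelliptic curves in \cite{CS}. For $\ell=2$ and fixed $f$, the comparison between the number of roots and the number of residue conditions at a prime dividing the twist appears in \cite{BT}. The use of finitely many split primes in Theorem \ref{thm:integral} resembles that of Akhtari--Bhargava \cite{AB} for Thue equations. Section \ref{sec:sums} uses Linnik's method of taking high powers in a large sieve, as in Duke--Kowalski \cite{DK} and Lemke Oliver--Smith \cite{LOS}.
\end{remark}

Section \ref{sec:local} gives a lower bound for $N_\loc$. Section \ref{sec:reciprocity} constructs the obstruction, and Section \ref{sec:sums} proves the equidistribution statement. Section \ref{sec:upper} combines them to prove both theorems. Throughout, $\ell$ is a prime dividing $m$, and implied constants may depend on $m$ and $d$.

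\section{Lower bounds for the number of locally soluble curves}\label{sec:local}

Let $\gamma_j$ be the proportion of permutations in $S_j$ that have a fixed point, and put $\gamma=\gamma_d$. Then $\gamma_j\geq1/2$ for $j\geq1$, and $5/8\leq\gamma\leq2/3$. Let $\mathcal P_f$ be the set of primes $p$ such that $f$ has a simple root in $\P^1(\F_p)$. When $\Delta(f)\neq0$, let $\nu(f)$ be the number of primes $p$ with $p^2\mid\Delta(f)$.

\subsection{Reductions of a typical form}

We use three standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item If $n\leq B$, a set of residue classes of forms modulo $n$ of density $\rho$ contains a proportion $\rho(1+O(n/B))$ of $V(B)$.
\item The proportion of forms over $\F_p$ that are separable with a given factorization type is the proportion of $S_d$ with that cycle type, up to $O(1/p)$.
\item The condition $p\mid\Delta$ has density $O(1/p)$, and the condition $p^2\mid\Delta$ has density $O(1/p^2)$.
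\end{enumerate}
The last estimate holds because $\Delta$ is irreducible, so the singular locus of $\Delta=0$ has codimension at least two in the space of forms. Above a smooth point modulo $p$, a fraction $1/p$ of the lifts satisfy $p^2\mid\Delta$.

\begin{lemma}\label{lem:typical}
Let $B$ be large.
\begin{enumerate}[(a)]
\item For each $K>0$, the proportion of $f\in V(B)$ with $\Delta(f)\neq0$ and $\nu(f)>k$ is $O_K(e^{-Kk})$, uniformly in $k$.
\item If $Q$ is large and $4Q^2\leq B$, then all but a proportion $O(\log Q/Q+Q^2/B)$ of $f\in V(B)$ satisfy $\#(\mathcal P_f\cap(Q,2Q])\geq Q/(4\log Q)$.
\item If $3\leq R\leq B^{1/2}$ and $K$ is large, then all but a proportion $O(K^{-2})$ of $f\in V(B)$ satisfy $\sum_{p\in\mathcal P_f,\,p\leq R}1/p\geq\gamma\log\log R-K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|\Delta(f)|\leq B^{2d}$, the primes counted by $\nu(f)$ have product at most $B^d$. If $\nu(f)>k$, the product $n$ of the smallest $j=\lfloor k/2d\rfloor$ of them therefore satisfies $n^2\leq B$. By (F1) and (F3), the proportion in (a) is $\ll(\sum_pCp^{-2})^j/j!$ for a constant $C$. This proves (a).

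By (F1)--(F3), the event $p\in\mathcal P_f$ has probability $\gamma+O(1/p+p/B)$. The events for distinct primes $p,p'$ with $pp'\leq B$ have covariance $O(pp'/B)$. So the count in (b) has mean $(\gamma+o(1))Q/\log Q+O(Q^2/B)$ and variance $\ll Q/\log Q+(Q/\log Q)^2Q^2/B$. The sum in (c) has mean $\gamma\log\log R+O(1)$ and variance $O(1)$. Chebyshev's inequality gives both claims.
\end{proof}

\subsection{Local solubility}

\begin{lemma}\label{lem:U}
There is a set $\mathcal U$ of primitive separable forms, of positive density, with the following property. If $f\in\mathcal U$, and $a\in\Q_{>0}$ is a unit at every prime outside $\mathcal P_f$, then $C_{a,f}$ is locally soluble.
\end{lemma}

\begin{proof}
We argue as in \cite[\S2]{BK}. Let $W\subset\mathbb A^{d+1}_\Z$ be the union of the closures of the images of the maps $h\mapsto h^k$, for primes $k\mid m$. Its generic fiber has dimension at most $d/2+1$, hence codimension at least two. Fix a large $P_0$. Let $\mathcal U$ consist of the separable forms with $c_d>0$ that have a simple root modulo every $p\leq P_0$ and do not reduce into $W$ modulo any $p>P_0$. These forms are primitive.

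By Ekedahl's theorem \cite{Eke}, the upper density of the forms that reduce into $W$ modulo some $p>M$ tends to zero as $M\to\infty$. Hence the density of $\mathcal U$ is the product of the local densities. These are positive and equal to $1-O(p^{-2})$, so the product is positive.

Now let $f$ and $a$ be as in the statement. There is a real point because $c_d/a>0$. If $p\in\mathcal P_f$, Hensel's lemma gives a $\Q_p$-point with $y=0$. Otherwise $p>P_0$ and $a$ is a $p$-adic unit. The reduction of $ay^m=f(x,1)$ is then geometrically integral \cite[Lemma 2.2]{BK}. For $P_0$ large it has a smooth $\F_p$-point by the Lang--Weil estimate, and this point lifts.
\end{proof}

\begin{proposition}\label{prop:lower}
For all large $T\leq B$ we have $N_\loc(T,B)\gg TB^{d+1}(\log T)^{\gamma-1}$.
\end{proposition}

\begin{proof}
Put $R=T^{1/30}$. By Lemma \ref{lem:typical}, there are $\gg B^{d+1}$ forms $f\in\mathcal U\cap V(B)$ that satisfy the inequality in (c), for a fixed large $K$, and the inequality in (b) for every power of two $Q\in[T^{1/4},T^{2/5}]$. Fix such an $f$. By Lemma \ref{lem:U}, it suffices to find $\gg T(\log T)^{\gamma-1}$ integers $a\leq T$ composed of primes in $\mathcal P_f$.

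Give weight $1/b$ to each squarefree product $b$ of primes in $\mathcal P_f\cap[2,R]$. The total weight is $\prod(1+1/p)\gg(\log T)^\gamma$. The weighted mean of $\log b$ is $\sum\log p/(p+1)\leq\log R+O(1)$. By Markov's inequality, the integers $b\leq R^3=T^{1/10}$ carry at least half of the weight.

Fix such a $b$. Choose powers of two $Q_1,Q_2\in[T^{0.30},T^{0.32}]$, and let $Q_3$ be the largest power of two not exceeding $T/(8bQ_1Q_2)$. Then $Q_3\in[T^{1/4},T^{2/5}]$. Each of these $\gg(\log T)^2$ choices yields $\gg T/(b(\log T)^3)$ triples of primes $q_i\in\mathcal P_f\cap(Q_i,2Q_i]$. The integer $a=bq_1q_2q_3\leq T$ determines $b$, and it determines the triple up to order. Summing over $b$ finishes the proof.
\end{proof}

\section{An obstruction from reciprocity}\label{sec:reciprocity}

Call $f$ \textit{generic} if $f(x,1)$ has degree $d$ and Galois group $S_d$. In this section $f$ is generic, $\Delta=\Delta(f)$, and $L=L_f=\Q(\theta)$ with $f(\theta,1)=0$. Thus
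\[
f(x,z)=c_dN_{L/\Q}(x-\theta z).
\]
The only proper subfield of $L$ is $\Q$, and the discriminant of $L$ divides $\Delta$. For $p\nmid\ell\Delta$ put
\[
r_p=\#\{\pp\mid p: N\pp=p\},\qquad n_p=\#\{\pp\mid p:N\pp\equiv1\bmod\ell\}.
\]
The primes above $p$ correspond to the irreducible factors of the binary form $f$ modulo $p$. So $r_p$ and $n_p$ depend only on $p\bmod\ell$ and the factorization type. Put $\epsilon_p=1$ if $p\equiv1\pmod\ell$, and $\epsilon_p=0$ otherwise.

\subsection{Ray class characters}

For $s$ squarefree and prime to $\ell\Delta$, let $X(s)$ be the $\F_\ell$-vector space of characters of order dividing $\ell$ of the ray class group of $L$ modulo $s$. We view $\chi\in X(s)$ as an id\`ele class character, trivial at the infinite places, with local components $\chi_\pp$. For $\pp\nmid s$, we write $\chi(\pp)$ for the value of $\chi_\pp$ on a uniformizer.

\begin{definition}
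A Hecke character of $L$ is \textbf{degenerate} if it equals $\psi\circ N_{L/\Q}$ for a Dirichlet character $\psi$.
\end{definition}

\begin{lemma}\label{lem:Y}
There is a subspace $Y\subset X(s)$ such that every $\chi\in Y$ is trivial on $\A_\Q^\times$, every nontrivial $\chi\in Y$ is nondegenerate, and
\[
\dim Y\geq\sum_{p\mid s}(n_p-2\epsilon_p)-\nu(f)-d-2 .
\]
\end{lemma}

\begin{proof}
The ray class group contains the quotient of $(\mathcal O_L/s)^\times$ by the image of $\mathcal O_L^\times$. The group $(\mathcal O_L/s)^\times$ has $\ell$-rank $\sum_{p\mid s}n_p$, and $\mathcal O_L^\times$ has at most $d$ generators. Hence $\dim X(s)\geq\sum_{p\mid s}n_p-d$.

The Dirichlet characters of order dividing $\ell$ that are unramified outside a finite set of primes $\Sigma$ form a space of dimension $\sum_{p\in\Sigma}\epsilon_p$, plus at most $2$ if $\ell\in\Sigma$. Restriction to $\A_\Q^\times$ maps $X(s)$ into such a space, with $\Sigma=\{p\mid s\}$. Its kernel $X^0$ therefore has codimension at most $\sum_{p\mid s}\epsilon_p$.

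Suppose that $\psi\circ N_{L/\Q}\in X(s)$. Then $\psi^\ell=1$, since $L$ contains no nontrivial abelian extension of $\Q$. If $p^2\nmid\Delta$, some prime $\pp\mid p$ is unramified; otherwise the discriminant of $L$ would have valuation at least $d/2$ at $p$. The norm from $L_\pp$ is surjective on units, so $\psi$ is unramified at $p$ unless $p\mid s$. Thus the degenerate elements of $X(s)$ form a subspace of dimension at most $\sum_{p\mid s}\epsilon_p+\nu(f)+2$. Take $Y$ to be a complement in $X^0$ to the subspace of its degenerate elements.
\end{proof}

\subsection{The element $x-\theta z$ at one prime}

\begin{lemma}\label{lem:localclass}
Suppose that $p^2\nmid\Delta$. There are integers $h_\pp$ for $\pp\mid p$, all zero if $p\nmid c_d$, with the following properties. Let $(x,z)\in\Z_p^2$ be primitive with $f(x,z)\neq0$. Put $\alpha=x-\theta z$ and $v=v_p(f(x,z))$.
\begin{enumerate}[(a)]
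\item If $v=0$, then $v_\pp(\alpha)=h_\pp$ for all $\pp\mid p$.
\item Suppose that $v\geq2$, or that $v\geq1$ and $p\nmid\Delta$. Then there is a prime $\pp_0\mid p$ with $L_{\pp_0}=\Q_p$ such that $v_{\pp_0}(\alpha)=h_{\pp_0}+v$ and $v_\pp(\alpha)=h_\pp$ for $\pp\neq\pp_0$.
\item Suppose that $v\geq1$ and $p\nmid\ell\Delta$. After $(x,z)$ is multiplied by a suitable unit, the classes of $\alpha$ in $L_\pp^\times/L_\pp^{\times\ell}$ for $\pp\neq\pp_0$ depend only on $\pp_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $f$ is nonzero modulo $p$. Write $f=\prod_{\pp\mid p}f_\pp$, with $f_\pp\in\Z_p[x,z]$ primitive and irreducible. Then $f_\pp(x,z)=c_\pp N_{L_\pp/\Q_p}(x-\theta z)$, where $c_\pp$ is the leading coefficient. Let $k_\pp$ be the residue degree and put $h_\pp=-v_p(c_\pp)/k_\pp$. For all $(x,z)\in\Z_p^2$ we have
\begin{equation}\label{eq:val}
v_\pp(x-\theta z)=h_\pp+v_p(f_\pp(x,z))/k_\pp\geq h_\pp .
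\end{equation}
By Hensel's lemma, the reduction of $f_\pp$ is a constant times a power of an irreducible form. It has at most one zero on $\P^1(\F_p)$, so $f_\pp$ takes a unit value and $h_\pp\in\Z$. Part (a) follows from \eqref{eq:val}.

In (b), we claim that $[x:z]$ is a simple root modulo $p$. This is clear if $p\nmid\Delta$. If $v\geq2$, move $(x,z)$ to $(0,1)$ by $\mathrm{SL}_2(\Z_p)$, so that $p^2\mid c_0$. The polynomial $\Delta$ lies in the ideal $(c_0,c_1^2)$, so $p\nmid c_1$, as claimed. Hence exactly one factor $f_{\pp_0}$ vanishes at $(x,z)$ modulo $p$, and this factor is linear. Now (b) follows from \eqref{eq:val}.

For (c), fix a primitive zero $(x_0,z_0)$ of $f_{\pp_0}$, and scale so that $(x,z)\equiv(x_0,z_0)\pmod p$. Let $\pp\neq\pp_0$. By \eqref{eq:val}, the element $x_0-\theta z_0$ has valuation $h_\pp$, and its difference from $\alpha$ has valuation greater than $h_\pp$. Their ratio is a principal unit, which is an $\ell$-th power because $p\neq\ell$.
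\end{proof}

\subsection{The condition on the last prime}

Fix a positive integer $b$ and a sign $e=\pm1$. Let $s$ be the product of the primes $p\nmid\ell\Delta$ that divide $b$ exactly once. Let $E$ consist of the other primes dividing $b$, together with the primes whose squares divide $\Delta$. Let $Y\subset X(s)$ be as in Lemma \ref{lem:Y}.

\begin{definition}
A \textbf{type} $\tau$ consists of a prime $\pp_\tau(p)$ of norm $p$ for each $p\mid s$, and a residue modulo $\ell$ for each prime of $L$ above $E$.
\end{definition}

There are at most $\ell^{d\#E}\prod_{p\mid s}r_p$ types. For $\chi\in Y$, define a Dirichlet character modulo $s$ and a character of ideals prime to $s$ by
\[
\psi_{\tau,\chi}(n)=\prod_{p\mid s}\chi_{\pp_\tau(p)}(n),\qquad\chi^\tau(\mathfrak a)=\chi(\mathfrak a)\,\psi_{\tau,\chi}(N\mathfrak a).
\]
The map $\chi\mapsto\chi^\tau$ is a homomorphism. If $\chi\neq1$, then $\chi^\tau$ is a nondegenerate character of order $\ell$ of the narrow ray class group modulo $s$.

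\begin{proposition}\label{prop:obstruction}
For each type $\tau$ there is a character $c_\tau$ of $Y$ with the following property. Let $q\nmid b\Delta$ be prime, and put $a=(bq)^e$. If $C_{a,f}(\Q)\neq\emptyset$, then there are a type $\tau$ and a prime $\qq$ of $L$ of norm $q$ such that
\begin{equation}\label{eq:condition}
\chi^\tau(\qq)=c_\tau(\chi)\qquad\text{for all }\chi\in Y.
\end{equation}
\end{proposition}

\begin{proof}
Take a rational point with $x,z$ coprime integers, and put $\alpha=x-\theta z$. Since $f$ has no rational root, $f(x,z)\in a\Q^{\times\ell}$. Write $\chi_p=\prod_{\pp\mid p}\chi_\pp$. As $\chi$ is trivial on $L^\times$, we have
\begin{equation}\label{eq:reciprocity}
\prod_p\chi_p(\alpha)=1\qquad(\chi\in Y).
\end{equation}
Let $\tau$ record the prime $\pp_0$ of Lemma \ref{lem:localclass}(b) for each $p\mid s$, and the residues $v_\pp(\alpha)\bmod\ell$ for the primes above $E$. We evaluate the factors of \eqref{eq:reciprocity}.

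If $p\in E$, then $\chi$ is unramified above $p$, so $\chi_p(\alpha)$ is determined by $\tau$.

If $p\notin E$ and $p\nmid sq$, then $\ell\mid v_p(f(x,z))$. Parts (a) and (b) of Lemma \ref{lem:localclass} give $\chi_p(\alpha)=\prod_{\pp\mid p}\chi(\pp)^{h_\pp}$.

If $p=q$, then $v_q(f(x,z))\equiv e\pmod\ell$. Part (b) gives a prime $\qq$ of norm $q$ with $\chi_q(\alpha)=\chi(\qq)^e\prod_{\pp\mid q}\chi(\pp)^{h_\pp}$.

If $p\mid s$, we may rescale $(x,z)$ as in part (c). This does not change $\chi_p(\alpha)$, because $\chi$ is trivial on $\Q_p^\times$. It does not change $f(x,z)$ modulo $\ell$-th powers, because $\ell\mid d$. Modulo $\ell$-th powers, the components of $\alpha$ away from $\pp_\tau(p)$ now depend only on $\tau$. The relation $c_dN(\alpha)\in(bq)^e\Q_p^{\times\ell}$ shows that the remaining component is $q^e$ times a class depending only on $\tau$ and $b$. Thus $\chi_p(\alpha)$ is $\chi_{\pp_\tau(p)}(q)^e$ times the value of $\chi_p$ on such a class.

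The product of $\chi(\pp)^{h_\pp}$ over all $\pp$ not above $E$ or $s$ is finite and independent of $q$. So \eqref{eq:reciprocity} says that $(\chi(\qq)\psi_{\tau,\chi}(q))^e$ is the value of $\chi$ on an id\`ele that depends only on $f$, $b$, $e$ and $\tau$. This is \eqref{eq:condition}.
\end{proof}

\begin{remark}
Equation \eqref{eq:reciprocity} is the reciprocity law for the Brauer class $\mathrm{Cor}_{L/\Q}(\chi,x/z-\theta)$. The obstruction is therefore of Brauer--Manin type.
\end{remark}

\section{Character sums over small primes}\label{sec:sums}

Let $f$ be generic, and let $\chi$ be a narrow ray class character of $L_f$ modulo $s$. Put
\[
S(\chi,Q)=\sum_{\substack{Q<q\leq2Q\\ q\text{ prime},\ q\nmid s\Delta(f)}}\ \sum_{N\qq=q}\chi(\qq).
\]

\begin{proposition}\label{prop:regular}
There are constants $A_0\geq2$ and $0<\delta\leq1/2$ such that all but $O(B^{d+2/3})$ forms $f\in V(B)$ are generic and have the following property. Let $s\leq B$ be squarefree and prime to $\ell$, and let $\chi$ be any nondegenerate character of order $\ell$ of the narrow ray class group of $L_f$ modulo $s$. Then
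\[
|S(\chi,Q)|\leq Q^{1-\delta}\qquad\text{for every power of two }Q\in[(\log B)^{A_0},B].
\]
\end{proposition}

We call these forms \textit{$B$-regular}. The proof needs two lemmas.

\begin{lemma}\label{lem:multiplicity}
For any number field $L$ of degree $d$, there are $O(B^3)$ generic $f\in V(B)$ with $L_f\cong L$. The bound is uniform in $L$.
\end{lemma}

\begin{proof}
The form is determined by $c_d$ and the algebraic integer $\beta=c_d\theta\in L$, whose conjugates are $O(B)$. There are $O(B^2)$ choices of $c_0$ and $c_d$. They determine $|N\beta|=|c_d^{d-1}c_0|\neq0$, which leaves $O(B^{1/2})$ choices for the ideal $(\beta)$, by the divisor bound.

Since $|N\beta|\geq1$, the logarithms of the absolute values of the conjugates of $\beta$ lie in a box of side $O(\log B)$. Divide this box into unit cubes. Two generators of one ideal that lie in the same cube differ by a unit whose conjugates are bounded, and there are $O(1)$ such units. Hence each ideal contributes $O((\log B)^d)$ values of $\beta$.
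\end{proof}

\begin{lemma}\label{lem:independent}
Let $L,L'$ be the fields of two generic forms, and let $\chi,\chi'$ be Hecke characters of $L,L'$ of order $\ell$, with $\chi$ nondegenerate. Let $M'$ be the Galois closure over $\Q$ of the extension of $L'$ cut out by $\chi'$. If $L$ does not embed in $M'$, then $F=L\otimes L'$ is a field, and $(\chi\circ N_{F/L})(\overline{\chi'}\circ N_{F/L'})$ is nontrivial.
\end{lemma}

\begin{proof}
We have $L\cap M'=\Q$, since $\Q$ is the only proper subfield of $L$. As $M'$ is Galois, $L$ and $M'$ are linearly disjoint. Hence $F=LL'$ is a field and $\Gal(LM'/L)\cong\Gal(M'/\Q)$.

Regard $\chi$ and $\chi'$ as Galois characters. If they agree on $\Gal(\overline\Q/F)$, then $\chi$ is trivial on $\Gal(\overline\Q/LM')$. It is then the restriction of a character of $\Gal(M'/\Q)$. This says that $\chi$ is degenerate, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
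By Cohen's quantitative form of Hilbert's irreducibility theorem \cite{Coh}, only $O(B^{d+1/2}\log B)$ forms in $V(B)$ are not generic.

Fix $Q$, and let $\mathcal F$ be the set of generic forms for which the inequality fails at $Q$. For each $f\in\mathcal F$ choose one pair $(s_f,\chi_f)$ for which it fails. Let $M_f$ be the Galois closure of the extension cut out by $\chi_f$. Define a completely multiplicative function $\lambda_f$ by
\[
\lambda_f(p)=\sum_{N\pp=p}\chi_f(\pp)\quad\text{if }p>(2d)^4\text{ and }p\nmid s_f\Delta(f),
\]
and $\lambda_f(p)=0$ otherwise. For $N\geq3$ put
\[
K(f,f')=\sum_{n\geq1}\lambda_f(n)\overline{\lambda_{f'}(n)}e^{-n/N}.
\]
We have $|\lambda_f(p)|\leq d$ and $e^{-n/N}\ll(N/n)^{1+1/\log N}$. Taking an Euler product gives
\begin{equation}\label{eq:diag}
K(f,f')\ll N(\log N)^{d^2}.
\end{equation}

Suppose that $L_f$ does not embed in $M_{f'}$. Let $\Xi$ be the primitive character of $F=L_f\otimes L_{f'}$ supplied by Lemma \ref{lem:independent}. It is nontrivial, so the Hecke $L$-function $L(w,\Xi)$ is entire. The discriminant of $F$ and the norm of the conductor of $\Xi$ are $B^{O(1)}$. The convexity bound \cite[Chapter 5]{IK} therefore gives $L(w,\Xi)\ll(B(1+|w|))^{O(1)}$ for $3/4\leq\Re w\leq2$.

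Let $p>(2d)^4$ be prime to $s_fs_{f'}\Delta(f)\Delta(f')$. The primes of $F$ of norm $p$ correspond to pairs of primes of norm $p$ in $L_f$ and $L_{f'}$. So the $p$-th coefficient of $L(w,\Xi)$ is $\lambda_f(p)\overline{\lambda_{f'}(p)}$. It follows that
\[
\sum_n\lambda_f(n)\overline{\lambda_{f'}(n)}n^{-w}=L(w,\Xi)G(w),
\]
where $G$ is an Euler product that is holomorphic for $\Re w\geq3/4$. In that region its factors are $1+O(p^{-3/2})$ at the primes just considered, and $1+O(p^{-3/4})$ at the $O(\log B)$ others. Hence $G(w)\ll B$. Multiply by $\Gamma(w)N^w$, apply Mellin inversion, and move the contour to $\Re w=3/4$. This gives
\begin{equation}\label{eq:offdiag}
K(f,f')\ll B^CN^{3/4}
\end{equation}
for a constant $C=C(d)\geq1$.

The field $M_{f'}$ has degree at most $d!\,\ell^d$, so it has $O(1)$ subfields. By Lemma \ref{lem:multiplicity}, for each $f'$ the bound \eqref{eq:offdiag} holds for all but $O(B^3)$ forms $f$. Put $D=4(d+1+C)$. For $N\geq B^D$, equations \eqref{eq:diag} and \eqref{eq:offdiag} give
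\begin{equation}\label{eq:rows}
\sum_{f\in\mathcal F}|K(f,f')|\ll B^3N(\log N)^{d^2}.
\end{equation}

Let $k$ be the least integer with $Q^k\geq B^D$, so that $Q^k\leq B^{D+1}$. Take $N=(2Q)^k$. Then $S(\chi_f,Q)^k=\sum_{n\leq N}a_n\lambda_f(n)$, where $a_n$ counts the ways to write $n$ as an ordered product of $k$ primes in $(Q,2Q]$. We have $\sum a_n^2\leq k!\,Q^k$.

The matrix $K$ is the Gram matrix of the $\lambda_f$ for the weight $e^{-n/N}$. Its operator norm is at most its largest absolute row sum. By \eqref{eq:rows},
\[
\#\mathcal F\cdot Q^{2k(1-\delta)}\leq\sum_{f\in\mathcal F}\Big|\sum_na_n\lambda_f(n)\Big|^2\ll k!\,Q^k\cdot B^3(2Q)^k(\log B)^{d^2}.
\]
For large $B$ we have $2k\leq\log B$, so $2^kk!\leq(\log B)^k\leq Q^{k/A_0}$. Therefore
\[
\#\mathcal F\ll B^{3+(D+1)(1/A_0+2\delta)}(\log B)^{d^2}.
\]
Take $A_0=4(D+1)$ and $\delta=1/(8(D+1))$. Summing over the $O(\log B)$ values of $Q$ leaves $O(B^4)$ exceptional generic forms.
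\end{proof}

\section{Upper bounds for the number of soluble curves}\label{sec:upper}

\subsection{Varying one prime}

For an integral form $f$, define a multiplicative function $Z_f$ by
\[
Z_f(p^v)=\begin{cases}r_p\,\ell^{2\epsilon_p-n_p},&v=1\text{ and }p\nmid\ell\Delta(f),\\ \ell^d,&\text{otherwise}.\end{cases}
\]
Here $r_p$ and $n_p$ are read off from the factorization of $f$ modulo $p$. Thus $Z_f(p^v)$ depends only on $f$ modulo $p$. Write $\omega(b)$ for the number of primes dividing $b$.

\begin{proposition}\label{prop:key}
Let $f$ be $B$-regular, let $b\leq B$ be a positive integer, and let $e=\pm1$. Let $Q\in[(\log B)^{A_0},B]$ be a power of two. The number of primes $q\in(Q,2Q]$ for which $C_{(bq)^e,f}$ has a rational point is
\[
\ll\ell^{(d+1)\nu(f)}\left(Z_f(b)\frac Q{\log Q}+\ell^{d\omega(b)}Q^{1-\delta}\right).
\]
\end{proposition}

\begin{proof}
The primes dividing $b\Delta(f)$ number $O(\log B)=O(Q^{1-\delta})$. To the others we apply Proposition \ref{prop:obstruction}. By orthogonality and regularity, the number of primes $\qq$ satisfying \eqref{eq:condition} for a given type is at most
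\[
\frac1{\#Y}\sum_{\chi\in Y}\overline{c_\tau(\chi)}\,S(\chi^\tau,Q)\ll\frac{Q}{\#Y\log Q}+Q^{1-\delta}.
\]
The number of types is at most $\ell^{d\#E}\prod_{p\mid s}r_p$, where $\#E\leq\nu(f)+\omega(b)-\omega(s)$. This is at most $\ell^{d\nu(f)+d\omega(b)}$. By Lemma \ref{lem:Y}, its ratio to $\#Y$ is $\ll\ell^{(d+1)\nu(f)}Z_f(b)$.
\end{proof}

\subsection{Integral forms}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Let $4\rho$ be the density of $\mathcal U$, and let $C_1$ be the implied constant in Proposition \ref{prop:key}. By Lemma \ref{lem:typical}(a), choose $\nu_0$ so that the forms with $\nu(f)>\nu_0$ have upper density less than $\rho$.

Call $p$ \textit{split} for $f$ if $p\equiv1\pmod\ell$ and $f$ has $d$ distinct roots in $\P^1(\F_p)$. At such a prime $Z_f(p)=d\ell^{2-d}$, which is less than $1$ because $d\geq5$. Choose $k$ with
\[
C_1\ell^{(d+1)\nu_0}(d\ell^{2-d})^k<1/10 .
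\]
The conditions of being split at the primes $p\equiv1\pmod\ell$ are independent, and have density $1/d!+O(1/p)$. So there is a $P$ such that, outside a set of density less than $\rho$, every form has at least $k$ split primes below $P$. For such a form let $b_f\leq P^k$ be the product of the first $k$.

Let $H$ be large, and let $Q$ be the power of two in $[(\log H)^{A_0},2(\log H)^{A_0})$. By Proposition \ref{prop:regular} and Lemma \ref{lem:typical}(b), a proportion at least $\rho$ of $f\in V(H)$ satisfy all of the following:
\begin{itemize}
\item $f\in\mathcal U$, $\nu(f)\leq\nu_0$, and $b_f$ is defined;
\item $f$ is $H$-regular;
\item $\mathcal P_f$ contains at least $Q/(4\log Q)$ primes $q\in(Q,2Q]$.
\end{itemize}
For each such $f$ and $q$, the curve $y^m=b_fq\,f(x,z)$ is locally soluble by Lemma \ref{lem:U}. By Proposition \ref{prop:key} with $e=-1$, it has a rational point for at most $(1/10+o(1))Q/\log Q$ of these primes. Hence for each such $f$ some $q$ gives a failure of the Hasse principle.

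Different $f$ give different forms $b_fq\,f$, because $f$ is primitive. We obtain $\gg H^{d+1}$ failures, of height at most $4P^kH(\log H)^{A_0}$. Taking $H=B/(4P^k(\log B)^{A_0})$ proves the theorem with $A=(d+1)A_0$.
\end{proof}

\subsection{The typical size of $Z_f$}

For $\sigma\in S_d$ and $u\in\F_\ell^\times$, let $r(\sigma)$ be the number of fixed points of $\sigma$. Let $n(\sigma,u)$ be the number of cycles of $\sigma$ whose length $k$ satisfies $u^k=1$. Put $\epsilon(u)=1$ if $u=1$, and $\epsilon(u)=0$ otherwise. Define
\[
Z(\sigma,u)=r(\sigma)\,\ell^{2\epsilon(u)-n(\sigma,u)},\qquad\Phi(t)=\E\big[\mathbf 1_{r\geq1}Z^t\big],
\]
where $\E$ is the average over $S_d\times\F_\ell^\times$. Then $\Phi(0)=\gamma$.

\begin{lemma}\label{lem:drift}
If $\ell<50$, or if $d$ is sufficiently large in terms of $\ell$, then $\Phi'(0)<0$.
\end{lemma}

\begin{proof}
We have $\Phi'(0)=\E[\mathbf 1_{r\geq1}\log Z]$. Suppose first that $\ell=2$. For $\sigma\neq1$ we have $n\geq r+1$, so $Z\leq r2^{1-r}\leq1$. For $\sigma=1$ we have $Z=d2^{2-d}<1$. This settles the case $\ell=2$.

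Now let $\ell$ be odd. Since $\log r\leq(r-1)\log2$ for $r\geq1$, and $\E[r]=1$, we have
\[
\E[\mathbf 1_{r\geq1}\log r]\leq(1-\gamma)\log2\leq\tfrac38\log2 .
\]
A cycle of length $k$ is counted by $n(\sigma,u)$ for $\gcd(k,\ell-1)$ values of $u$. The average of $\mathbf 1_{r\geq1}$ times the number of $k$-cycles is $1$ for $k=1$, and is $\gamma_{d-k}/k\geq1/(2k)$ for $2\leq k\leq d-1$. Using $\gamma\leq2/3$, we obtain
\[
(\ell-1)\Phi'(0)\leq\tfrac38(\ell-1)\log2+\Big(\tfrac13-\tfrac12G_{\ell,d}\Big)\log\ell,\qquad G_{\ell,d}=\sum_{k=2}^{d-1}\frac{\gcd(k,\ell-1)}k .
\]
So it suffices to show that
\[
G_{\ell,d}>R_\ell:=\frac23+\frac{3(\ell-1)\log2}{4\log\ell}.
\]
The sum $G_{\ell,d}$ increases to infinity with $d$, which proves the claim for large $d$.

For $\ell<50$ it remains to check the least admissible $d$. We have $G_{3,6}=61/30>1.62>R_3$ and $G_{5,5}=7/3>1.96>R_5$. For $\ell\geq7$, evaluate the terms $k=\ell-1$ and $k=(\ell-1)/2$ exactly, and use $\gcd(k,\ell-1)\geq\gcd(k,2)$ in the others. With $H_j=\sum_{i\leq j}1/i$, this gives
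\[
G_{\ell,\ell}\geq G^*_\ell:=H_{\ell-1}+\tfrac12H_{(\ell-1)/2}+1-\frac6{\ell-1}.
\]
Both $G^*_\ell$ and $R_\ell$ increase with $\ell$. The remaining primes are covered by
\[
G^*_7>3.3>R_{13},\qquad G^*_{17}>5.3>R_{31},\qquad G^*_{37}>6.7>R_{43},\qquad G^*_{47}>7.1>R_{47}.\qedhere
\]
\end{proof}

\begin{Example}[$m=3$, $d=6$]\label{ex:36}
The cycle types in $S_6$ with a fixed point give the following values.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|ccccccc|}
\hline Type & $111111$ & $11112$ & $1122$ & $1113$ & $123$ & $114$ & $15$\\ \hline
Number of $\sigma$ & $1$ & $15$ & $45$ & $40$ & $120$ & $90$ & $144$\\
$Z(\sigma,1)$ & $2/27$ & $4/27$ & $2/9$ & $1/3$ & $1/3$ & $2/3$ & $1$\\
$Z(\sigma,2)$ & $6$ & $4/3$ & $2/9$ & $3$ & $1/3$ & $2/3$ & $1$\\ \hline
\end{tabular}
\end{center}
Hence $\gamma=91/144$ and $\Phi(1)=113/243$, so that $\gamma-\Phi(1)>1/6$.
\end{Example}

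\subsection{Completing the proof of Theorem \ref{thm:100}}

\begin{proof}[Proof of Theorem \ref{thm:100}]
Let $\ell$ be the least prime factor of $m$. By Lemma \ref{lem:drift}, there is $t\in(0,1]$ with $\Phi(t)<\gamma$. We prove the theorem for any positive $\eta<\gamma-\Phi(t)$. The value for $(3,6)$ then follows from Example \ref{ex:36}.

Fix a small $\varepsilon>0$, and put $U=T^{1/(4\log\log T)}$. The lower bound on $T$ ensures that $U/2\geq(\log B)^{A_0}$ for large $B$. We discard three sets of pairs $(a,f)$, each of size $O_\varepsilon(TB^{d+1}/(\log T)^2)$.
\begin{itemize}
\item The pairs for which $f$ is not $B$-regular. Here we use Proposition \ref{prop:regular} and $T\leq B$.
\item The pairs with $\ell^{(d+1)\nu(f)}>(\log T)^\varepsilon$. Here we use Lemma \ref{lem:typical}(a) with $K$ large in terms of $\varepsilon$.
\item The pairs for which $a$ has no prime factor greater than $U$. The number of such $a\leq T$ is $\ll T\exp(-\log T/(2\log U))$, by \cite[Theorem III.5.1]{Ten}.
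\end{itemize}

In every remaining pair, $a=bq$ for a prime $q>U$. Fix $f$ and $b$. Cover $(U,T/b]$ by intervals $(Q,2Q]$, where $Q$ runs over the powers of two in $[U/2,T/b]$. On each interval we have both Proposition \ref{prop:key}, with $e=1$, and the trivial bound $O(Q/\log Q)$. Since $\min(1,X)\leq X^t$, the number of $q$ giving a rational point is
\begin{equation}\label{eq:fixedb}
\ll(\log T)^\varepsilon\,\frac Tb\left(\frac{Z_f(b)^t}{\log U}+\frac{\ell^{d\omega(b)}}{U^\delta}\right).
\end{equation}

We now sum \eqref{eq:fixedb} over all $f\in V(B)$ and $b\leq T$. We have $\sum_{b\leq T}\ell^{d\omega(b)}/b\ll(\log T)^{O(1)}$, and $U$ exceeds every fixed power of $\log T$. So the second term contributes $O(TB^{d+1}/(\log T)^2)$.

For the first term, let $g(p^v)$ be the average of $Z_f(p^v)^t$ over $f$ modulo $p$, and extend $g$ multiplicatively. Since $b\leq B$, fact (F1) and the Chinese remainder theorem give
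\[
\sum_{f\in V(B)}Z_f(b)^t\ll B^{d+1}g(b).
\]
The values $g(p^v)$ are bounded. By (F2) and (F3), for $p\neq\ell$ we have
\[
g(p)=\frac1{d!}\sum_{\sigma\in S_d}Z(\sigma,p\bmod\ell)^t+O(1/p).
\]
Mertens' theorem for progressions modulo $\ell$ then gives
\[
\sum_{b\leq T}\frac{g(b)}b\ll\exp\Big(\sum_{p\leq T}\frac{g(p)}p\Big)\ll(\log T)^{\Phi(t)}.
\]
Collecting these estimates, we find that
\[
N_\glob(T,B)\ll_\varepsilon TB^{d+1}(\log T)^{\Phi(t)-1+\varepsilon}\log\log T .
\]
Dividing by the lower bound of Proposition \ref{prop:lower}, with $\varepsilon<\gamma-\Phi(t)-\eta$, completes the proof.
\end{proof}

\end{document}
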